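\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On unitary modules and their tensor products in vertex operator
algebra theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hi}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Po}{\mathcal P}
\newcommand{\vac}{{\bf 1}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
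We prove that a simple unitary vertex operator algebra is strongly
local, and hence generates a conformal net, whenever it is strongly
finitely generated. We further prove that its unitary modules, with
continuous conformal weights allowed, are exactly the representations
of this net. In particular, the unitary modules form a braided tensor
category. No rationality or cofiniteness condition is needed. These
results rest on an energy bound of optimal order that is uniform in
the module.
\end{abstract}

\section{Introduction}

The tensor product theory begun in \cite{HL} seeks an associative and
braided product on as large a category of modules for a vertex operator
algebra as possible. Its foundations were examined in \cite{HLLZ}. It
was shown there that the commutator formula can replace the Jacobi
identity in the definition of intertwining operator when the central
charge is nonzero, but cannot replace it in the definition of module.
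The theory is now well developed for $C_1$-cofinite modules; see
\cite{HLZ}, \cite{Hu}, \cite{M}. Many natural modules lie outside this
class. A generic irreducible module for the Virasoro algebra is not
$C_1$-cofinite, and the product of two such modules is expected to be a
direct integral. The purpose of this paper is to obtain a tensor
category containing {\it all} the unitary modules for {\it any} strongly
finitely generated simple unitary vertex operator algebra $V$.

The representations of a conformal net always form a braided tensor
category \cite{FRS}, \cite{G1}. Two open problems have prevented the use
of this fact. The first is the conjecture of Carpi, Kawahigashi, Longo
and Weiner \cite{CKLW} that every simple unitary vertex operator algebra
is {\it strongly local}: its smeared vertex operators satisfy polynomial
energy bounds, and those with disjoint supports generate commuting von
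Neumann algebras. A strongly local algebra generates a conformal net
$\A_V$. The second problem is whether the unitary $V$-modules are the
same as the representations of $\A_V$. We solve both problems for
strongly finitely generated $V$ (Theorems \ref{locality} and
\ref{equivalence}). This class contains all the simple unitary
$W$-algebras and all the simple unitary $C_2$-cofinite vertex operator
algebras.

Strong locality was proved in \cite{CKLW} for algebras generated in
weights $1$ and $2$ and for their unitary subalgebras. Carpi, Tanimoto
and Weiner \cite{CTW} proved it for the unitary $W_3$-algebras. The
modules of many rational examples were integrated in \cite{G2}, and
those of the Virasoro algebra in \cite{W2}. The strongest general result
that we know is the recent solution of both problems for strongly
rational $V$ in \cite{O}. That work also proves complete rationality and
identifies the two tensor products, which we do not do here. In the
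opposite direction, Henriques and Tener \cite{HT} have constructed a
unitary vertex operator algebra from every conformal net, and a module
from every representation with discrete spectrum and finite-dimensional
weight spaces. As far as we know, even polynomial energy bounds were
not available in the generality considered here.

For vertex operator algebras and their weak modules we follow \cite{LL},
and for unitarity and conformal nets we follow \cite{CKLW}. Section 2
contains the definitions and the facts that we need about the Virasoro
algebra. In Section 3 we show that on states of energy at most $N$, a
field of weight $w$ at a point has norm at most a constant times $N^w$.
In Section 4 we convert this into a bound by the {\it local} energy and
deduce strong locality. The idea of obtaining strong locality from local
energy bounds, and these from diffeomorphism covariance, is due to
\cite{CTW} (cf.\ \cite{DF}). There the starting point is a bound of
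order $w-1$ on zero modes, which has to be verified in each example. In
Section 5 we show that every unitary module is locally equivalent to
$V$. In Section 6 we prove the Jacobi identity in an arbitrary
representation of $\A_V$ and obtain the tensor category. A crude
preliminary estimate is proved in the Appendix.

Here is the reason to expect the bound of Section 3. Suppose that a
generator of weight $\Delta$ has size $\lambda^\Delta$, with $\lambda$
much larger than $N$. Normal ordering then shows that every field of
weight $w$ has size at most about $\lambda^w$. A commutator loses at
least one unit of weight, so it is smaller than the corresponding
product by the factor $N/\lambda$. But an operator that lowers the
energy and nearly commutes with its adjoint must itself be small. The
commutator formula alone would only bound each field by fields of higher
weight. It is the rest of the Jacobi identity that closes the argument.

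\section{Unitary modules and the Virasoro algebra}

Throughout this paper $V=\coprod_{w\ge0}V_{(w)}\ne\C\vac$ is a simple
unitary vertex operator algebra, with conformal vector $\omega$, central
charge $c$ and PCT operator $\Theta$. We assume that $V$ is {\it strongly
finitely generated}. This means that $V$ is spanned by the vectors
$a^1_{(-n_1)}\cdots a^k_{(-n_k)}\vac$, where $n_i\ge1$ and the $a^i$ lie
in a fixed finite set of homogeneous vectors.

For $b\in V_{(w)}$ we write $Y(b,x)=\sum_n b_nx^{-n-w}$, and we extend
$b\mapsto b_n$ linearly. We put $L_n=\omega_n$ and
$b^*=e^{L_1}(-1)^{L_0}\Theta b$. For $a\in V_{(\Delta)}$ and $b\in V$,
the following hold on any weak module:
\begin{align}
[a_p,b_q]&=\sum_{j\ge0}\binom{p+\Delta-1}{j}(a_{(j)}b)_{p+q},\label{comm}\\
(a_{(-1)}b)_n&=\sum_{p\le-\Delta}a_pb_{n-p}+\sum_{p>-\Delta}b_{n-p}a_p,
\label{nop}\\
(L_{-1}a)_n&=-(n+\Delta)a_n.\label{der}
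\end{align}
Strong finite generation will be used only through the next lemma.

\begin{lem}\label{gens}
There are $d\ge1$ and a finite set $\F$ of primary vectors $a=a^*$, of
weights between $1$ and $d$, with the following property. Each
$V_{(w)}$, $w\ge1$, is spanned by elements of $\F\cup\{\omega\}$, vectors
$L_{-1}b$, and vectors $a_{(-1)}b$ with $a,b$ homogeneous of positive
weight.
\end{lem}

\begin{proof}
Let $d$ bound the weights of a set of strong generators. For $w>d$ the
last two kinds of vectors suffice. For any $w$, the orthogonal
complement of $L_{-1}V_{(w-1)}+L_{-2}V_{(w-2)}$ in $V_{(w)}$ is the space
of primary vectors. This space is stable under the antilinear involution
$*$, so it has a basis of fixed vectors. Let $\F$ be the union of these
bases for $1\le w\le d$.
\end{proof}

\begin{defi}
A {\it unitary $V$-module} consists of a separable Hilbert space
$\Hi=\Hi_M$, a self-adjoint operator $L_0\ge0$ on $\Hi$, and a weak
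$V$-module structure on $M=\bigcup_N P_N\Hi$, where $P_N$ is the spectral
projection of $L_0$ for $(-\infty,N]$. We require that $\omega_0$ act as
$L_0$ and that
\[
\langle\phi,b_n\psi\rangle=\langle(b^*)_{-n}\phi,\psi\rangle
\qquad(\phi,\psi\in M).
\]
A {\it morphism} is a bounded operator that restricts to a module map.
\end{defi}

Every irreducible unitary module in the usual sense is an example, but
$L_0$ may also have continuous spectrum. By the closed graph theorem,
$b_nP_N$ is bounded. Since $[L_0,b_n]=-nb_n$, we have
$e^{i\theta L_0}b_ne^{-i\theta L_0}=e^{-in\theta}b_n$ and
$b_nP_N=P_{N-n}b_n$.

The following is a simple form of a lemma of Buchholz \cite{Bu}.

\begin{lem}\label{lower}
Let $X$ and $X^\dagger$ be mutually adjoint operators on $M$, and let
$\delta>0$. Suppose that $XP_K\Hi\subset P_{K-\delta}\Hi$ for all $K$.
Then $\|XP_N\|^2$ and $\|X^\dagger P_N\|^2$ are at most
$(N/\delta+1)\|P_N[X,X^\dagger]P_N\|$.
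\end{lem}

\begin{proof}
Put $\beta=\|P_N[X,X^\dagger]P_N\|$. For $K\le N$,
\[
\|X^\dagger P_K\|^2\le\|XP_K\|^2+\beta
=\|P_{K-\delta}XP_K\|^2+\beta\le\|X^\dagger P_{K-\delta}\|^2+\beta .
\]
Iterate, and use the fact that $P_K=0$ for $K<0$.
\end{proof}

Taking $X=L_n$, we obtain the familiar linear bound
\begin{equation}\label{linear}
\|L_n\psi\|\le C(1+|n|)^{3/2}\|(L_0+1)\psi\|.
\end{equation}
Let $\Hi^\infty$ be the Fr\'echet space of smooth vectors for $L_0$. Put
$S^1=\R/2\pi\Z$ and $e_n(\theta)=e^{in\theta}$. For
$f=\sum\hat f_ne_n\in C^\infty(S^1)$, put $T(f)=\sum\hat f_nL_n$, an
operator on $\Hi^\infty$. We recall the following from \cite{GW},
\cite{TL} and \cite{FH}. The proofs use (\ref{linear}) and the Virasoro
relations, and do not require $L_0$ to be diagonalizable.

\begin{prop}\label{vir}
(a) For real $h$, every power of $T(h)$ is essentially self-adjoint on
$\Hi^\infty$, and $e^{itT(h)}$ preserves $\Hi^\infty$.

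(b) Let $\gamma_s$, $0\le s\le1$, be a smooth path of diffeomorphisms of
$S^1$ starting at the identity, and put
$h_s=\dot\gamma_s\circ\gamma_s^{-1}$. There are unitaries $U_s$
preserving $\Hi^\infty$, with $U_0=1$, such that for $\psi\in\Hi^\infty$
the path $U_s\psi$ is smooth in $\Hi^\infty$ and has derivative
$iT(h_s)U_s\psi$.

(c) Let $g>0$ and $\ell=\frac1{2\pi}\int d\theta/g$. If
$\gamma_1'=1/(\ell g)$ in (b), then
$U_1T(g)U_1^*=\ell^{-1}L_0+\kappa(g)$, where
\[
\kappa(g)=\frac c{24}(\hat g_0-\ell^{-1})-\frac c{48\pi}\int\frac{g'^2}{g}\,d\theta
\ \ge\ -\frac c{48\pi}\int\frac{g'^2}{g}\,d\theta .
\]
In particular, $T(g)\ge\kappa(g)$.
\end{prop}

\section{Scale-invariant energy bounds}

In this section $M$ is a unitary $V$-module and $N\ge1$ is real. The
letter $C$ denotes constants that do not depend on $M$ or on $N$.

For $b\in V$ we set
\[
\|b\|_N=\Big\|\sum_nP_Nb_nP_N\Big\|=\|P_NY(b,1)P_N\|.
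\]
The sum is finite, and $\|b\|_N$ is nondecreasing in $N$. Bounds on such
quantities are in the spirit of \cite{FHe}. For $F\in C_c^\infty(\R)$ put
$b[F]=\sum_nF(n/N)b_n$, and write $F(x)=\int\hat F(t)e^{-itx}dt$. Then
$P_Kb[F]P_K$ is the integral against $\hat F$ of the conjugates of
$P_KY(b,1)P_K$ by $e^{itL_0/N}$. Hence
\begin{equation}\label{mult}
\|P_Kb[F]P_K\|\le\|\hat F\|_1\,\|b\|_K\qquad\mbox{for all }K.
\end{equation}
We fix a real even $F_0\in C_c^\infty(\R)$, supported in $[-2,2]$ and
equal to $1$ on $[-1,1]$. Thus $\|b\|_N=\|P_Nb[F_0]P_N\|$.

\begin{lem}\label{Tbound}
We have $\|\omega\|_N\le CN^2$.
\end{lem}

\begin{proof}
Put $h=\epsilon N^{-1}\sum_nF_0(n/N)e_n$, where $\epsilon>0$ is
independent of $N$ and so small that $|h|\le1/2$. Then $\int h'^2\le CN$.
Proposition \ref{vir}(c), applied to $g=1\pm h$, gives
$\mp T(h)\le L_0+CN$. Since $T(h)=\epsilon N^{-1}\omega[F_0]$, the lemma
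follows.
\end{proof}

We measure the size of the generators by
\[
\lambda(N)=\max\big(\{N\}\cup\{\|a\|_N^{1/\wt a}\mid a\in\F\}\big).
\]

\begin{lem}\label{composite}
For $b\in V_{(w)}$ we have $\|b\|_N\le C\lambda(2^wN)^w$.
\end{lem}

\begin{proof}
We use induction on $w$ and Lemma \ref{gens}. The assertion holds for
$\vac$, for the elements of $\F$ and for $\omega$. By (\ref{der}) and
(\ref{mult}), $\|L_{-1}b\|_N\le CN\|b\|_N$.

It remains to treat $a_{(-1)}b$, where $a\in V_{(\Delta)}$. Let $\chi$ be
a smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on
$[1,\infty)$. By (\ref{nop}) and (\ref{comm}),
\[
(a_{(-1)}b)_n=\sum_p\chi(p/N)a_pb_{n-p}+\sum_p(1-\chi(p/N))b_{n-p}a_p
+\sum_{j\ge0}c_j(a_{(j)}b)_n,
\]
where
\[
c_j=\sum_p\big(1_{p\le-\Delta}-\chi(p/N)\big)\binom{p+\Delta-1}{j},
\qquad |c_j|\le CN^{j+1}.
\]
Sum over $n$ and multiply by $P_N$ on both sides. In the first two sums
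only $|p|\le N$ contributes, and the intermediate energy is at most $2N$.
These sums therefore become
\[
P_N\,a[\chi F_0]\,P_{2N}Y(b,1)P_N\quad\mbox{and}\quad
P_NY(b,1)P_{2N}\,a[(1-\chi)F_0]\,P_N .
\]
By (\ref{mult}),
\[
\|a_{(-1)}b\|_N\le C\|a\|_{2N}\|b\|_{2N}+C\sum_{j\ge0}N^{j+1}\|a_{(j)}b\|_N .
\]
The weight of $a_{(j)}b$ is less than that of $a_{(-1)}b$ by $j+1$, and
$N\le\lambda(N)$. This completes the induction.
\end{proof}

The next lemma is an inequality in the opposite direction.

\begin{lem}\label{gain}
For $a\in\F$ and $N\ge4$ we have
\[
\|a\|_N^2\le C\sum_{j\ge0}N^{j+1}\|a_{(j)}a\|_{8N}.
\]
\end{lem}

\begin{proof}
Let $\Delta=\wt a$. Choose a real smooth $G$, supported in $[1,5]$ and
equal to $1$ on $[3,4]$, and put $X=a[G]$. Then $X$ lowers the energy by
at least $N$, and $X^\dagger=\sum_qG(q/N)a_{-q}$. By (\ref{comm}),
\[
[X,X^\dagger]=\sum_{j,p}G(p/N)\binom{p+\Delta-1}{j}
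\sum_nG\Big(\frac{p-n}N\Big)(a_{(j)}a)_n .
\]
Apply (\ref{mult}) to the inner sum for each of the $O(N)$ values of $p$.
Lemma \ref{lower} then gives
\begin{equation}\label{high}
\|XP_{8N}\|^2\le C\sum_{j\ge0}N^{j+1}\|a_{(j)}a\|_{8N}.
\end{equation}

We now recover the low modes of $a$ from $X$. Since $a$ is primary,
$[L_m,a_p]=((\Delta-1)m-p)a_{m+p}$. Choose a smooth $\phi\ge0$, supported
in $[3,4]$ and equal to $1$ on $[13/4,15/4]$. Then
$S=\sum_p\phi(p/N)\ge N/4$. Put
\[
\Phi(x,y)=\frac{F_0(x+y)\phi(y)}{(\Delta-1)x-y}.
\]
The denominator equals $(\Delta-1)(x+y)-\Delta y$, which is negative on
the support of the numerator. So $\Phi$ is smooth and supported in
$[-6,-1]\times[3,4]$, and
\[
a[F_0]=\frac1{NS}\sum_{m,p}\Phi(m/N,p/N)[L_m,a_p].
\]
Let $G_1$ be smooth, supported in $[-7,0]$ and equal to $1$ on $[-6,-1]$.
Then $\Phi(x,y)=G_1(x)G(y)\Phi(x,y)$. Expand the last factor in a Fourier
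integral. The double sum becomes the integral, against the integrable
function $\hat\Phi$, of the commutators of a rotated copy of
$\omega[G_1]$ with a rotated copy of $X$. When we multiply by $P_N$ on
both sides, all intermediate energies are at most $8N$. Therefore
\[
\|a\|_N\le CN^{-2}\|\omega\|_{8N}\|XP_{8N}\|\le C\|XP_{8N}\|
\]
by Lemma \ref{Tbound}. Now use (\ref{high}).
\end{proof}

Combining the last two lemmas we obtain:

\begin{thm}\label{scale}
For each $b\in V_{(w)}$ there is a constant $C$ such that
\[
\|P_NY(b,1)P_N\|\le CN^w
\]
for all $N\ge1$ and all unitary $V$-modules.
\end{thm}

\begin{proof}
Put $\mu(N)=\lambda(N)/N\ge1$, $K=2^{2d+2}$ and $\rho=1-1/(2d)$. For
$a\in\F$ of weight $\Delta$ and $N\ge4$, Lemmas \ref{gain} and
\ref{composite} give $\|a\|_N^2\le CN\lambda(KN)^{2\Delta-1}$. Hence
$\mu(N)\le C\mu(KN)^\rho$, where we may take $C\ge1$. Iterating, we get
\[
\log\mu(N)\le\frac{\log C}{1-\rho}+\rho^j\log\mu(K^jN)\qquad(j\ge1).
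\]
By Proposition \ref{crude}, $\mu$ grows at most polynomially, so the last
term tends to $0$ as $j\to\infty$. Thus $\mu$ is bounded independently of
$M$. The theorem follows from Lemma \ref{composite}.
\end{proof}

\begin{rema}
The exponent cannot be lowered. For a nonzero quasi-primary $b$ of weight
$w\ge1$, the vector $P_NY(b,1)\vac$ already has norm of order $N^w$.
\end{rema}

\section{Local energy bounds and strong locality}

In this section $M$ is again a unitary $V$-module. We put
$V_{\le w}=\coprod_{j\le w}V_{(j)}$ and $b(f)=\sum_n\hat f_nb_n$, at first
for trigonometric polynomials $f$. Note that $[L_0,b(f)]=b(if')$.

\begin{prop}\label{smeared}
Let $b\in V_{\le w}$ and $p=w+1$. For $N\ge1$ and $\psi\in M$,
\[
\|b(f)\psi\|\le CN^w\sum_{j=0}^pN^{-j}\|f^{(j)}\|_1\,
\|(1+L_0/N)^{2p}\psi\|,
\]
where $C$ depends only on $b$.
\end{prop}

\begin{proof}
Put $R=(1+L_0/N)^{-1}$, $Q_0=P_N$ and $Q_j=P_{2^jN}-P_{2^{j-1}N}$ for
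$j\ge1$. By Theorem \ref{scale} and rotation invariance,
\[
\|Q_jb(f)Q_l\|\le C\|f\|_1(2^{\max(j,l)}N)^w .
\]
Since $\|RQ_j\|\le2^{1-j}$ and $p>w$, summation gives
$\|R^pb(f)R^p\|\le CN^w\|f\|_1$. Finally,
$R^{-1}b(f)=b(f)R^{-1}+N^{-1}b(if')$, and so
\[
b(f)R^{2p}=\sum_{j=0}^p\binom pjN^{-j}R^p\,b(i^jf^{(j)})\,R^{p+j}.
\qedhere
\]
\end{proof}

The case $N=1$ is a polynomial energy bound. So $b(f)$ is defined for all
smooth $f$ and acts continuously on $\Hi^\infty$, with formal adjoint
$b(f)^\dagger=b^*(\bar f)$. By (\ref{comm}), smeared fields with disjoint
supports commute on $\Hi^\infty$.

By an {\it interval} we mean a nonempty, nondense, open arc of $S^1$.
Take $a=\omega$ in (\ref{comm}) and expand in powers of $p$. We get
\begin{equation}\label{Lb}
[L_p,b_q]=-(p+q)b_{p+q}+p\,(L[0]b)_{p+q}+\sum_{j\ge2}p^j(b^j)_{p+q}
\end{equation}
for certain $b^j\in V$. Here $L[0]$, the operator introduced in
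\cite{Z}, is $L_0$ plus a linear combination of the $L_n$ with $n>0$. So
$L[0]$ is diagonalizable on $V$, and its eigenvectors with eigenvalue $w$
lie in $V_{\le w}$.

\begin{lem}\label{cov}
Let $\gamma_s$ and $U_s$ be as in Proposition \ref{vir}(b). Assume one of
the following:

(i) $L[0]b=wb$, and all the $\gamma_s$ are affine on an interval
containing $\supp f$;

(ii) $b$ is quasi-primary of weight $w$, and all the $\gamma_s$ are
M\"obius transformations.

\noindent Then $U_sb(f)U_s^*=b(f_s)$, where
$f_s\circ\gamma_s=(\gamma_s')^{w-1}f$.
\end{lem}

\begin{proof}
In both cases
\[
i[T(h_s),b(f_s)]=b\big((w-1)h_s'f_s-h_sf_s'\big)=b(\partial_sf_s).
\]
In case (ii) this is the usual relation for $L_{-1},L_0,L_1$. In case (i)
it follows from (\ref{Lb}), because $h_s''$ vanishes near $\supp f_s$.
Hence $\langle U_s\phi,b(f_s)U_s\psi\rangle$ is constant for
$\phi,\psi\in\Hi^\infty$.
\end{proof}

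A {\it cutoff} is a smooth function $g:S^1\to[0,1]$. It is {\it adapted}
to $f$ if $g=1$ on an interval containing $\supp f$. We let $H_g$ be the
closure of $T(g)+r_g$, where $r_g=1+\frac c{12}\|g''\|_\infty$. By
(\ref{Lb}), if $g$ is adapted to $f$ then
\begin{equation}\label{Hb}
[H_g,b(f)]=b(if')\qquad\mbox{on }\Hi^\infty.
\end{equation}

\begin{thm}\label{localbound}
For every cutoff $g$ we have $H_g\ge1$. If $g$ is adapted to $f$,
$b\in V_{\le w}$ and $p=w+1$, then
\[
\|b(f)\psi\|\le C\sum_{j=0}^p\|f^{(j)}\|_1\,\|H_g^{2p}\psi\|
\qquad(\psi\in\Hi^\infty).
\]
\end{thm}

\begin{proof}
For $0<\epsilon<1$ put $g_\epsilon=g+\epsilon(1-g)$ and
$\ell=\frac1{2\pi}\int d\theta/g_\epsilon\ge1$. Choose a diffeomorphism
$\gamma$ with $\gamma'=1/(\ell g_\epsilon)$. Let
$\gamma_s(\theta)=(1-s)\theta+s\gamma(\theta)$ and $U=U_1$. A nonnegative
function satisfies $g'^2\le2\|g''\|_\infty\,g$, so
$\kappa(g_\epsilon)+r_g\ge1$. By Proposition \ref{vir}(c),
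\[
U(T(g_\epsilon)+r_g)U^*=\ell^{-1}L_0+\kappa(g_\epsilon)+r_g\ge1+L_0/\ell .
\]
Letting $\epsilon\to0$ gives $H_g\ge1$.

For the second assertion we may assume that $L[0]b=wb$. Each $\gamma_s$
is affine on the interval where $g=1$, and $\gamma$ has slope $1/\ell$
there. By Lemma \ref{cov}(i), $Ub(f)U^*=b(f_1)$, where
$\|f_1^{(j)}\|_1=\ell^{j-w}\|f^{(j)}\|_1$. Apply Proposition
\ref{smeared} with $N=\ell$. All powers of $\ell$ cancel, and we obtain
\[
\|b(f)\psi\|\le C\sum_{j=0}^p\|f^{(j)}\|_1\,
\|(T(g_\epsilon)+r_g)^{2p}\psi\|
\]
with $C$ independent of $\epsilon$. Now let $\epsilon\to0$.
\end{proof}

For an interval $I$, let $\Po(I)$ be the algebra of noncommutative
polynomials in the symbols $b(f)$ with $\supp f\subset I$. It acts on
$\Hi_M^\infty$ for every $M$. Each $X\in\Po(I)$ has an adapted cutoff $g$
supported in $I$, that is, one equal to $1$ on an interval containing the
supports of all the test functions in $X$. Let $\D_g$ be the Fr\'echet
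space of smooth vectors for $H_g$. By Proposition \ref{vir}(a),
$\Hi^\infty$ is dense in $\D_g$. By Theorem \ref{localbound} and
(\ref{Hb}), the closure of $X$ acts continuously on $\D_g$, and
$XH_g^{-n}$ is bounded for large $n$. The adjoint of $XH_g^{-n}$ equals
$H_g^{-n}X^\dagger$ on $\D_g$.

Let $\B_M(I)$ be the von Neumann algebra generated by the closures of the
$b(f)$ with $b\in V$ and $\supp f\subset I$. We write $\A_V(I)$ for
$\B_V(I)$.

\begin{lem}\label{bounded}
The algebra $\B_M(I)$ is generated by the operators $b(f)H_g^{-n}$, where
$g$ is adapted to $f$, $\supp g\subset I$ and $n$ is large. It contains
the operators $XH_g^{-n}$ for $X\in\Po(I)$ and $g,n$ as above. M\"obius
transformations act covariantly on the algebras $\B_M(I)$.
\end{lem}

\begin{proof}
The operator $A=b(f)H_g^{-n}$ lies in $\B_M(I)$, because $H_g$ and the
closure of $b(f)$ are affiliated with $\B_M(I)$. Conversely, the closure
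of $b(f)$ is the closure of $AH_g^n$. It is therefore affiliated with the
algebra generated by $A$ and $H_g^{-n}$, and $H_g^{-n}$ is obtained by
taking $b=\vac$. The second assertion follows by moving powers of $H_g$
through the factors of $X$ with (\ref{Hb}). Finally, $V$ is spanned by
the derivatives of quasi-primary vectors. By (\ref{der}), quasi-primary
fields already generate $\B_M(I)$, and Lemma \ref{cov}(ii) applies.
\end{proof}

\begin{thm}\label{locality}
If the intervals $I$ and $J$ are disjoint, then $\B_M(I)$ and $\B_M(J)$
commute. In particular, $V$ is strongly local, and $\A_V$ is an
irreducible conformal net.
\end{thm}

\begin{proof}
Let $A=XH^{-n}$ and $B=Y\tilde H^{-m}$ be generators of the two algebras
as in Lemma \ref{bounded}. On $\Hi^\infty$, each of $X,X^\dagger,H$
commutes with each of $Y,Y^\dagger,\tilde H$. Differentiating as in Lemma
\ref{cov}, we see that $e^{it\tilde H}$ commutes with $X$ and $H$ on
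$\Hi^\infty$. So bounded functions of $\tilde H$ commute with $A$ and
with bounded functions of $H$. In the same way, bounded functions of $H$
commute with $B$. For $\psi\in\Hi^\infty$ we now have
\begin{gather*}
A^*B^*\psi=\tilde H^{-m}H^{-n}X^\dagger Y^\dagger\psi=B^*A^*\psi,\\
AB^*H^n\psi=\tilde H^{-m}AH^nY^\dagger\psi=\tilde H^{-m}Y^\dagger X\psi
=B^*AH^n\psi .
\end{gather*}
Since $H^n\Hi^\infty$ is dense, $A$ commutes with $B$ and $B^*$. For
$M=V$, this and the polynomial energy bounds constitute strong locality.
A simple strongly local vertex operator algebra generates an irreducible
conformal net by \cite[Section 6]{CKLW}.
\end{proof}

\section{Local equivalence of unitary modules}

A {\it representation} of $\A_V$ is a family of normal unital
$*$-representations $\pi_I$ of the algebras $\A_V(I)$ on one separable
Hilbert space, compatible with inclusions of intervals. In this section
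we show that every unitary module $M$ gives a representation. We do so by
showing that a state of $M$, viewed on smaller and smaller intervals,
converges {\it in norm} to the vacuum.

We work on $\Hi=\Hi_V\oplus\Hi_M$ and write $\B(J)$ for
$\B_{V\oplus M}(J)$. Let $I=(-\pi/2,\pi/2)$. Let $\delta_t$ be the
M\"obius flow of the vector field $-\sin\theta\,\partial_\theta$, and put
$D=T(-\sin\theta)$ and $U_t=e^{itD}$. In the coordinate
$x=\tan(\theta/2)$, the map $\delta_t$ is $x\mapsto e^{-t}x$. We fix a
unit vector $\xi$ whose spectral support for $L_0$ lies in an interval of
length $1/2$. Such vectors span a dense subspace of $\Hi$. Put
$\xi_t=U_t^*\xi$, and let $\varphi_t$ be the state of $\B(I)$ defined by
$\xi_t$.

\begin{prop}\label{normconv}
As $t\to\infty$, the states $\varphi_t$ converge in norm to a normal
state $\varphi$ of $\B(I)$.
\end{prop}

\begin{proof}
Let $A\in\B(I)$ be self-adjoint with $\|A\|\le1$, and let $t\ge0$. Then
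$y=U_tAU_t^*$ lies in $\B(\delta_tI)$, and $\delta_tI$ has length at most
$4e^{-t}$. Put $y(\theta)=e^{i\theta L_0}ye^{-i\theta L_0}$. This is
$2\pi$-periodic, because $e^{2\pi iL_0}$ commutes with all fields. The
operator
\[
y_n=\frac1{2\pi}\int e^{in\theta}y(\theta)\,d\theta
\]
lowers $L_0$ by $n$, and $y_n^*=y_{-n}$. By Theorem \ref{locality},
$y(\theta)$ and $y(\theta')$ commute unless $\theta$ and $\theta'$ are
within $4e^{-t}$ of each other. Hence $\|[y_1,y_{-1}]\|\le Ce^{-t}$, and
Lemma \ref{lower} gives $\|y_{\pm1}\xi\|\le C_\xi e^{-t/2}$.

Now $D$ is a linear combination of $L_1$ and $L_{-1}$. By the choice of
$\xi$, we have
$\langle L_{\pm1}\xi,y\xi\rangle=\langle L_{\pm1}\xi,y_{\pm1}\xi\rangle$.
Therefore
\[
\Big|\frac d{dt}\varphi_t(A)\Big|\le2|\langle D\xi,y\xi\rangle|
\le C_\xi'e^{-t/2}
\]
uniformly in $A$. The right-hand side is integrable, and the normal
states form a norm-closed set.
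\end{proof}

\begin{lem}\label{moments}
For $X\in\Po(I)$ we have
$\lim_{t\to\infty}\langle\xi_t,X\xi_t\rangle=\langle\vac,X\vac\rangle$.
\end{lem}

\begin{proof}
We may take $X=a^1(f_1)\cdots a^n(f_n)$, with $a^i$ quasi-primary of
weight $\Delta_i$. By weak commutativity, for large $K$ the series
\[
Q_\xi(z)=\prod_{i<j}(z_i-z_j)^K\,
\langle\xi,Y(a^1,z_1)\cdots Y(a^n,z_n)\xi\rangle
\]
is a Laurent polynomial. By associativity, its Taylor expansion at
$z_i=1+y_i$ is
\[
\prod_{i<j}(y_i-y_j)^K\,
\big\langle\xi,Y\big(Y(a^1,y_1)\cdots Y(a^n,y_n)\vac,1\big)\xi\big\rangle .
\]
The component in $V_{(w)}$ of the inner vector contributes the terms of
degree $d_0+w$, where $d_0=K\binom n2-\sum_i\Delta_i$. Since
$V_{(0)}=\C\vac$, the contribution of $w=0$ is the same for all unit
vectors $\xi$. So $Q_\xi-Q_\vac$ vanishes to order greater than $d_0$ at
$(1,\dots,1)$.

The $n$-point distributions are the boundary values of the corresponding
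rational functions from the region $|z_1|>\cdots>|z_n|$. In the
coordinates $x_i$, the difference of the distributions for $\xi$ and for
$\vac$ therefore has the form
\[
q(x)\prod_{i<j}(x_i-x_j-i0)^{-K},
\]
where $q$ is smooth and vanishes to order greater than $d_0$ at $0$. The
product is a homogeneous distribution. By Lemma \ref{cov}(ii), replacing
$X$ by $U_tXU_t^*$ amounts to replacing $q(x)$ by $e^{td_0}q(e^{-t}x)$.
This function tends to $0$ with all its derivatives, uniformly on compact
sets. Since $U_t\vac=\vac$, the lemma follows.
\end{proof}

\begin{prop}\label{isvacuum}
We have $\varphi(A)=\langle\vac,A\vac\rangle$ for all $A\in\B(I)$.
\end{prop}

\begin{proof}
Since $\varphi$ is normal, it is given by a vector
$\zeta\in\Hi\otimes\ell^2$, with operators acting on the first factor.
For a cutoff $g$ supported in $I$, Lemma \ref{moments} shows that
$\|H_g^n\xi_t\|$ is bounded for $t\ge0$. Hence $\zeta$ is a smooth vector
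for $H_g$.

Let $g$ be adapted to $X\in\Po(I)$, and let $E_r$ be the spectral
projection of $H_g$ for $[1,r]$. Then $XE_r\in\B(I)$, and
\[
\|X(1-E_r)\psi\|\le Cr^{-1}\|H_g^{n+1}\psi\|
\]
for a suitable $n$. Thus $XE_r$ approximates $X$ uniformly on the vectors
$\xi_t$ and $\zeta$. By Proposition \ref{normconv} and Lemma
\ref{moments}, $\langle\zeta,X\zeta\rangle=\langle\vac,X\vac\rangle$.

Next we claim that $\Po(I)\vac$ is dense in $\Hi_V^\infty$. This is the
Reeh--Schlieder argument. Suppose that a continuous functional $\alpha$
annihilates $\Po(I)\vac$. For $b\in V_{(w)}$, the distribution
$\sum_{n\ge0}\alpha(b_{-n}\vac)e^{in\theta}$ is the boundary value of a
holomorphic function, and it vanishes on $I$. So it is zero, and
$\alpha(b)=\alpha(b_{-w}\vac)=0$. This proves the claim. It follows that
$\Po(I)\vac$ is a core for every $H_g^n$ on $\Hi_V$.

The rule $W(X\vac)=X\zeta$ now defines an isometry
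$W:\Hi_V\to\Hi\otimes\ell^2$. It intertwines the self-adjoint operators
$H_g$ on a core, so it intertwines their bounded functions. Consequently
$W$ intertwines $b(f)H_g^{-n}$ on the dense set $H_g^n\Po(I)\vac$, and it
intertwines the adjoint $H_g^{-n}b(f)^\dagger$ on $\Po(I)\vac$. By Lemma
\ref{bounded}, $W$ intertwines all of $\B(I)$. Since $W\vac=\zeta$, we
are done.
\end{proof}

\begin{thm}\label{integrable}
For every unitary $V$-module $M$ there is a unique representation $\pi^M$
of $\A_V$ on $\Hi_M$ that carries each generator $b(f)H_g^{-n}$ of Lemma
\ref{bounded} to the corresponding operator on $\Hi_M$. It therefore
carries the closure of each smeared field on $\Hi_V$ that is supported in
an interval to the closure of the same field on $\Hi_M$.
\end{thm}

\begin{proof}
For an interval $J$, restriction to $\Hi_V$ is a normal surjection
$\B(J)\to\A_V(J)$. Its kernel is $(1-z(J))\B(J)$, where $z(J)$ is the
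central projection onto the closed span of $\B(J)'\Hi_V$. These
projections are M\"obius covariant, and they decrease as $J$ increases.

Let $\theta_0$ be an endpoint of $J$. The flow of
$(1-\cos(\theta-\theta_0))\partial_\theta$ enlarges $J$ for one sign of
the time. So the corresponding unitary group maps $z(J)\Hi$ into itself
for a half-line of times. Its generator is bounded below, so its matrix
coefficients are boundary values of holomorphic functions. Hence the
whole group preserves $z(J)\Hi$. The flows attached to the two endpoints
generate the M\"obius group. Thus $z=z(J)$ does not depend on $J$, and it
commutes with $U_t$.

By Proposition \ref{isvacuum},
\[
\langle\xi,z\xi\rangle=\varphi_t(z)\longrightarrow\langle\vac,z\vac\rangle=1 .
\]
So $z\xi=\xi$ for a total set of vectors $\xi$, and $z=1$. The
restriction $\B(J)\to\A_V(J)$ is thus an isomorphism. We define $\pi^M_J$
to be its inverse followed by restriction to $\Hi_M$. Compatibility and
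uniqueness follow from Lemma \ref{bounded}.
\end{proof}

\section{The Jacobi identity in representations of the net and the
tensor product}

In this section we show that every representation of $\A_V$ comes from a
unitary module. The commutator formula is a local identity, and it passes
to any representation at once. By Proposition A.2 of \cite{HLLZ}, this
formula does not suffice to define a module. We must also transfer
(\ref{nop}), and for this we shall put (\ref{nop}) in a local form.

We use the following known result. A representation of a conformal net is
diffeomorphism covariant \cite{DFK}, \cite{He} and has positive energy
\cite{W1}. A continuous positive energy representation of the Virasoro
group is a direct integral of highest weight representations \cite{Ze},
\cite{NS}. Together these give:

\begin{prop}\label{repvir}
Let $\pi$ be a representation of $\A_V$ on $\K$. There are a self-adjoint
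operator $L_0\ge0$ on $\K$ and a unitary action of the Virasoro algebra
with central charge $c$ on $\bigcup_NP_N\K$ with the following
properties. The operators $e^{i\theta L_0}$ implement the rotations, and
$\pi_I(e^{iT(f)})=e^{iT(f)}$ for real $f$ supported in $I$.
\end{prop}

For $a\in V_{(\Delta)}$, $b\in V$ and smooth functions $\chi$ and $f$,
consider the series
\[
\mathcal N(\chi,f)=\sum_{p\le-\Delta}a(\chi e_p)\,b(fe_{-p})
+\sum_{p>-\Delta}b(fe_{-p})\,a(\chi e_p).
\]
The next lemma does not assume the Jacobi identity. The test functions in
it are those supported in a fixed open set $O\subset S^1$.

\begin{lem}\label{normal}
Let $H\ge1$ be self-adjoint. Suppose that for $u=a,b$ we have operators
$u(f)$ on the smooth vectors of $H$, linear in $f$, such that
\[
[H,u(f)]=u(if'),\qquad\|u(f)\psi\|\le C\|f\|_{C^k}\|H^k\psi\|
\]
for some $k$. Then $\mathcal N(\chi,f)\psi$ converges and depends
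continuously on $\chi$, $f$ and the smooth vector $\psi$. If moreover
$O=S^1$ and fields with disjoint supports commute, then
$\mathcal N(\chi,f)=0$ whenever $\chi$ and $f$ have disjoint supports.
\end{lem}

\begin{proof}
The hypotheses bound $\|H^mu(fe_q)\psi\|$ by $|q|^{k+m}$ times seminorms
of $f$ and $\psi$, for $q\ne0$. For $q\ge1$ we also have
\[
(H+q)\,u(fe_q)=u(fe_q)H+u(if'e_q),\qquad\|(H+q)^{-1}\|\le1/q .
\]
Iterating this identity, we see that $\|H^mu(fe_q)\psi\|$ decreases
faster than any power of $q$ as $q\to+\infty$, with bounds given by
seminorms of $f$ and $\psi$. In both halves of $\mathcal N(\chi,f)$ the
right-hand factor is of this kind, while the left-hand factor grows only
polynomially in $p$. This proves the first assertion.

If the supports are disjoint, the series equals
$\sum_{p\in\Z}a(\chi e_p)b(fe_{-p})$. Insert factors $r^{|p|}$ with
$r<1$. The result is the value of the two-variable distribution defined
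by $a$ and $b$ on the test function
\[
\chi(\theta)f(\theta')\sum_pr^{|p|}e^{ip(\theta-\theta')}.
\]
As $r\to1$, the Poisson kernel tends to $0$ with all its derivatives away
from the diagonal. So the Abel sum of the series is $0$, and hence so is
its sum.
\end{proof}

\begin{thm}\label{equivalence}
The functor $M\mapsto\pi^M$ is an equivalence from the category of
unitary $V$-modules to the category of representations of $\A_V$.
\end{thm}

\begin{proof}
A morphism of unitary modules commutes with $L_0$, with all smeared
fields on $\Hi^\infty$, and with bounded functions of each $H_g$. So it
commutes with the generators in Lemma \ref{bounded} and with their
adjoints. Conversely, an intertwiner of representations commutes with
$e^{itT(g)}$ whenever the real function $g$ is supported in an interval.
By the Trotter formula it commutes with $L_0$. It therefore preserves
smooth vectors and vectors of bounded energy, and it commutes with every
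$b(f)$, by a partition of unity. Thus the functor is fully faithful.

Let $\pi$ be a representation on $\K\ne0$, and define $L_0$, $T(g)$,
$H_g$ and $\K^\infty$ by means of Proposition \ref{repvir}. Since
$\A_V(I)$ is a type III factor, $\pi_I$ is implemented by a unitary
$W_I:\Hi_V\to\K$. For a cutoff $g$ supported in $I$, this unitary
intertwines the two operators $H_g$, so $W_I^*\K^\infty\subset\D_g$. For
$\supp f\subset I$ we define $b(f)$ on $\K^\infty$ to be
\[
W_I\,\overline{b(f)}\,W_I^*=\pi_I\big(b(f)H_g^{-n}\big)H_g^n,
\]
where $g$ is adapted to $f$. This operator is linear in $f$ and does not
change when $I$ is enlarged. A partition of unity extends the definition
to all $f$. We have $\omega(f)=T(f)$. By Theorem \ref{localbound} and
(\ref{linear}),
\[
\|b(f)\psi\|\le C\|f\|_{C^k}\|(L_0+1)^k\psi\|
\]
for some $k$. Rotation covariance gives
\[
e^{i\theta L_0}b(f)\psi=b\big(f(\cdot-\theta)\big)e^{i\theta L_0}\psi ,
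\]
and the right-hand side is smooth in $\theta$. So $b(f)$ preserves
$\K^\infty$, and $[L_0,b(f)]=b(if')$. The operator $b_n=b(e_n)$ lowers
$L_0$ by $n$. It preserves $M=\bigcup_NP_N\K$, and the lower truncation
condition holds on $M$.

Any polynomial identity on $\Hi_V^\infty$ among fields supported in $I$
extends by continuity to $\D_g$, for an adapted $g$ supported in $I$. It
therefore holds on $\K^\infty$. Use a partition of unity by functions
supported in arcs shorter than $\pi/2$; any two such arcs lie in a common
interval. We obtain on $M$ the vacuum property, the relation
$(b_n)^\dagger=(b^*)_{-n}$, and formulas (\ref{comm}) and (\ref{der}).

To prove (\ref{nop}), let $f$ and $\chi$ be supported in $I$, with
$\chi=1$ near $\supp f$. On $\Hi_V^\infty$, formula (\ref{nop}) and Lemma
\ref{normal} with $H=L_0+1$ give
\[
(a_{(-1)}b)(f)=\mathcal N(1,f)=\mathcal N(\chi,f).
\]
Let $g$ be adapted to $\chi$ and supported in $I$. By Lemma \ref{normal}
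with $H=H_g$, both outer terms are continuous on $\D_g$. So they agree on
$\D_g$, and hence on $\K^\infty$. Applying Lemma \ref{normal} on $\K$
with $H=L_0+1$, we conclude that $(a_{(-1)}b)(f)=\mathcal N(1,f)$ on
$\K^\infty$. By linearity this holds for every $f$, and $f=e_n$ gives
(\ref{nop}).

Formula (\ref{comm}) implies the associator formula for $a_{(j)}b$ with
$j\ge0$. Formula (\ref{nop}) is the case $j=-1$, and (\ref{der}) then
gives the cases $j<-1$. So $M$ is a weak $V$-module
\cite[Section 4.4]{LL}. It is a unitary module, and $\pi^M=\pi$ by
construction.
\end{proof}

The representations of any conformal net form a unitary braided tensor
category under Connes fusion \cite{FRS}, \cite{G1}. Combining this with
Theorems \ref{locality} and \ref{equivalence} we have:

\begin{coro}
Let $V$ be a simple, unitary, strongly finitely generated vertex operator
algebra. For any unitary $V$-modules $M_1$ and $M_2$, the vectors of
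bounded energy in the Connes fusion of $\pi^{M_1}$ and $\pi^{M_2}$ form a
unitary $V$-module $M_1\boxtimes M_2$. With this product the unitary
$V$-modules form a braided tensor category, with unit object $V$ and with
unitary associativity and braiding isomorphisms. \qed
\end{coro}

\begin{rema}
Two questions are not settled here. The conjecture of \cite{CKLW} remains
open for algebras that are not strongly finitely generated; Sections 4--6
would apply to any simple unitary algebra satisfying Theorem \ref{scale}.
Also, we have not proved that $M_1\boxtimes M_2$ agrees with the
$P(z)$-tensor product of \cite{HL}, \cite{HLZ} when $M_1$ and $M_2$ are
$C_1$-cofinite. For strongly rational $V$ this agreement is proved in
\cite{O}.
\end{rema}

\renewcommand{\thethm}{A.\arabic{thm}}
\setcounter{thm}{0}
\section*{Appendix: A preliminary polynomial bound}

The iteration in the proof of Theorem \ref{scale} raises the energy at
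each step, so it needs an a priori bound on $\lambda(N)$. We obtain one
from a cruder version of the same argument that stays below a fixed
energy.

\begin{prop}\label{crude}
For every unitary $V$-module, $\lambda(N)$ is bounded by a polynomial in
$N$.
\end{prop}

\begin{proof}
Fix $N\ge1$. Put $|b|=\max_n\|P_Nb_nP_N\|$, and let $\nu$ be the largest
of $1$ and the numbers $|a|^{1/\wt a}$ for $a\in\F\cup\{\omega\}$. Then
$\nu$ is finite. Below, $C$ denotes constants independent of $N$.

For $a\in V_{(\Delta)}$ we may rewrite (\ref{nop}) as
\[
(a_{(-1)}b)_n=\sum_{p<0}a_pb_{n-p}+\sum_{p\ge0}b_{n-p}a_p
-\sum_{-\Delta<p<0}[a_p,b_{n-p}].
\]
Multiply by $P_N$ on both sides. The first two sums have at most $2N+1$
nonzero terms in all, and their intermediate energies are at most $N$.
Hence
\[
|a_{(-1)}b|\le(2N+1)|a|\,|b|+C\sum_{j\ge0}|a_{(j)}b|,
\qquad|L_{-1}b|\le CN|b|.
\]
By Lemma \ref{gens} and induction, $|b|\le CN^C\nu^w$ for each
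$b\in V_{(w)}$.

Now let $a\in\F\cup\{\omega\}$ have weight $\Delta$, and let
$1\le n\le N$. The vectors $a_{(j)}a$, $j\ge0$, have weight at most
$2\Delta-1$. So Lemma \ref{lower} and (\ref{comm}) give
\[
\|a_{\pm n}P_N\|^2\le CN^C\nu^{2\Delta-1}.
\]
Since $\Delta a_0=[L_1,a_{-1}]$, we also have
\[
\|P_Na_0P_N\|\le\|L_{-1}P_N\|\,\|a_{-1}P_N\|+\|a_1P_N\|\,\|L_1P_N\|.
\]
With (\ref{linear}), these inequalities give
$|a|\le CN^C\nu^{\Delta-1/2}$. If $\nu>1$, choose $a$ with
$|a|=\nu^\Delta$. We obtain $\nu^{1/2}\le CN^C$. Finally,
$\|a\|_N\le(2N+1)|a|$.
\end{proof}

\begin{thebibliography}{CKLW}

\bibitem[Bu]{Bu} D. Buchholz, Harmonic analysis of local operators,
{\em Comm. Math. Phys.} {\bf 129} (1990), 631--641.

\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner,
From vertex operator algebras to conformal nets and back, {\em Mem. Amer.
Math. Soc.} {\bf 254} (2018), no. 1213.

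\bibitem[CTW]{CTW} S. Carpi, Y. Tanimoto and M. Weiner, Local energy
bounds and strong locality in chiral CFT, {\em Comm. Math. Phys.}
{\bf 390} (2022), 169--192.

\bibitem[DFK]{DFK} C. D'Antoni, K. Fredenhagen and S. K\"oster,
Implementation of conformal covariance by diffeomorphism symmetry,
{\em Lett. Math. Phys.} {\bf 67} (2004), 239--247.

\bibitem[DF]{DF} W. Driessler and J. Fr\"ohlich, The reconstruction of
local observable algebras from the Euclidean Green's functions of
relativistic quantum field theory, {\em Ann. Inst. H. Poincar\'e A}
{\bf 27} (1977), 221--236.

\bibitem[FeH]{FH} C. J. Fewster and S. Hollands, Quantum energy
inequalities in two-dimensional conformal field theory, {\em Rev. Math.
Phys.} {\bf 17} (2005), 577--612.

\bibitem[FrH]{FHe} K. Fredenhagen and J. Hertel, Local algebras of
observables and pointlike localized fields, {\em Comm. Math. Phys.}
{\bf 80} (1981), 555--561.

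\bibitem[FRS]{FRS} K. Fredenhagen, K.-H. Rehren and B. Schroer,
Superselection sectors with braid group statistics and exchange algebras,
I, {\em Comm. Math. Phys.} {\bf 125} (1989), 201--226.

\bibitem[GW]{GW} R. Goodman and N. R. Wallach, Projective unitary
positive-energy representations of ${\rm Diff}(S^1)$, {\em J. Funct.
Anal.} {\bf 63} (1985), 299--321.

\bibitem[G1]{G1} B. Gui, Categorical extensions of conformal nets,
{\em Comm. Math. Phys.} {\bf 383} (2021), 763--839.

\bibitem[G2]{G2} B. Gui, Unbounded field operators in categorical
extensions of conformal nets, arXiv:2010.03095.

\bibitem[He]{He} A. Henriques, Loop groups and diffeomorphism groups of
the circle as colimits, {\em Comm. Math. Phys.} {\bf 366} (2019),
537--565.

\bibitem[HT]{HT} A. Henriques and J. Tener, Every conformal net has an
associated unitary VOA, preprint, 2025.

\bibitem[Hu]{Hu} Y.-Z. Huang, $C_1$-cofiniteness and vertex tensor
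categories, preprint, 2025.

\bibitem[HL]{HL} Y.-Z. Huang and J. Lepowsky, A theory of tensor products
for module categories for a vertex operator algebra, I, {\em Selecta
Math. (N.S.)} {\bf 1} (1995), 699--756.

\bibitem[HLLZ]{HLLZ} Y.-Z. Huang, J. Lepowsky, H. Li and L. Zhang, On the
concepts of intertwining operator and tensor product module in vertex
operator algebra theory, {\em J. Pure Appl. Algebra} {\bf 204} (2006),
507--535.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic
tensor category theory for generalized modules for a conformal vertex
algebra, I--VIII, arXiv:1012.4193 and its sequels.

\bibitem[LL]{LL} J. Lepowsky and H. Li, {\em Introduction to Vertex
Operator Algebras and Their Representations}, Progress in Math., Vol.
227, Birkh\"auser, Boston, 2004.

\bibitem[M]{M} R. McRae, Rigidity for pivotal braided r-categories of
moderate growth and applications to vertex operator algebras,
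arXiv:2611.17732.

\bibitem[NS]{NS} K.-H. Neeb and H. Salmasian, Classification of positive
energy representations of the Virasoro group, {\em Int. Math. Res. Not.}
(2015), no. 18, 8620--8656.

\bibitem[O]{O} OpenAI, Strongly rational unitary vertex operator algebras
and conformal nets, preprint, 2026, github.com/openai/math.

\bibitem[TL]{TL} V. Toledano Laredo, Integrating unitary representations
of infinite-dimensional Lie groups, {\em J. Funct. Anal.} {\bf 161}
(1999), 478--508.

\bibitem[W1]{W1} M. Weiner, Conformal covariance and positivity of energy
in charged sectors, {\em Comm. Math. Phys.} {\bf 265} (2006), 493--506.

\bibitem[W2]{W2} M. Weiner, Local equivalence of representations of
${\rm Diff}^+(S^1)$ corresponding to different highest weights,
{\em Comm. Math. Phys.} {\bf 352} (2017), 759--772.

\bibitem[Ze]{Ze} C. Zellner, On the existence of regular vectors, in:
{\em Representation Theory -- Current Trends and Perspectives}, Eur.
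Math. Soc., Z\"urich, 2017.

\bibitem[Zh]{Z} Y. Zhu, Modular invariance of characters of vertex
operator algebras, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

\end{thebibliography}
\end{document}
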